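\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Ht}{\mathbb{H}}
\newcommand{\Bp}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\title[Bergman Projection on Reinhardt Domains]{$L^p$ Mapping Properties of the Bergman Projection on Pseudoconvex Reinhardt Domains}
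\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Omega\subset\cx^n$ be any bounded pseudoconvex Reinhardt domain, and let $\frac{3n-2}{2n}<p<\frac{3n-2}{n-2}$, which in $\cx^2$ means $1<p<\infty$. We prove that the Bergman projection is bounded on $L^p(\Omega,\abs{z_1\cdots z_n}^{p-2})$, determine when, for $p>2$, it maps $L^p(\Omega)$ onto the corresponding weighted Bergman space, and show that its boundedness on $L^p(\Omega)$ is decided by the norms of the monomials. For $n\geq3$ the range of $p$ cannot be enlarged, even for convex domains.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Results}
This paper concerns the $L^p$ behavior of the Bergman projection $\Bp_\Omega$ of a bounded pseudoconvex Reinhardt domain $\Omega\subset\cx^n$, $n\geq 2$. No regularity of the boundary is assumed. For a weight $\omega$, we write $A^p(\Omega,\omega)$ for the holomorphic functions in $L^p(\Omega,\omega)=L^p(\Omega,\omega\,dV)$. On the Hartogs triangle $\Ht=\{\abs{z_2}<\abs{z_1}<1\}$, Chakrabarti and Zeytuncu \cite{CZ} proved that $\Bp_\Ht$ maps $L^p(\Ht)$ boundedly onto $A^p(\Ht,\abs{z_1}^{p-2})$ for $p\geq2$. To extend this to every $\Omega$, set
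\[
\delta(z)=\abs{z_1\cdots z_n},\qquad p_n=\frac{3n-2}{n-2},\qquad p_n'=\frac{3n-2}{2n},
\]
so that $(p_2',p_2)=(1,\infty)$ and $(p_3',p_3)=(\frac76,7)$. Let $\mathcal A$ be the set of $\alpha\in\Z^n$ with $z^\alpha\in L^2(\Omega)$, and let $q$ denote the exponent conjugate to $p$.

\begin{theorem}\label{thm-bdd}
(a) If $p_n'<p<p_n$, then $\Bp_\Omega$ is bounded and surjective from $L^p(\Omega,\delta^{p-2})$ to $A^p(\Omega,\delta^{p-2})$, with a bound depending only on $n$ and $p$.

(b) If $2<p<p_n$, then $\Bp_\Omega$ is bounded from $L^p(\Omega)$ to $A^p(\Omega,\delta^{p-2})$. It is surjective if and only if
\begin{equation}\label{eq-onto}
\inf_{\alpha\in\mathcal A}\frac{\norm{\delta z^\alpha}_{L^2(\Omega)}}{\norm{z^\alpha}_{L^2(\Omega)}}>0.
\end{equation}
\end{theorem}

For all other power weights, including $\omega\equiv1$, the only obstruction to boundedness comes from single monomials:

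\begin{theorem}\label{thm-test}
Let $p_n'<p<p_n$ and $\omega=\abs{z_1}^{s_1}\cdots\abs{z_n}^{s_n}$, with $s_j\in\rl$. Then $\Bp_\Omega$ is bounded on $L^p(\Omega,\omega)$ if and only if
\begin{equation}\label{eq-test}
\sup_{\alpha\in\mathcal A}\frac{\norm{z^\alpha}_{L^p(\Omega,\omega)}\norm{z^\alpha}_{L^q(\Omega,\omega^{1-q})}}{\norm{z^\alpha}^2_{L^2(\Omega)}}<\infty.
\end{equation}
The norm is bounded in terms of $n$, $p$ and this supremum.
\end{theorem}

A \emph{monomial polyhedron} is a bounded domain defined by $n$ inequalities $\abs{z^{b}}<1$ with $b\in\Z^n$. Part (a) of the next result contains the theorem of \cite{CZ}.

\begin{corollary}\label{cor}
(a) If $\Omega$ is a monomial polyhedron and $2\leq p<p_n$, then $\Bp_\Omega(L^p(\Omega))=A^p(\Omega,\delta^{p-2})$. For $\Omega=\Ht$ this space is $A^p(\Ht,\abs{z_1}^{p-2})$.

(b) If $\Omega$ is convex and $p_n'<p<p_n$, then $\Bp_\Omega$ is bounded on $L^p(\Omega)$, with a bound depending only on $n$ and $p$.
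\end{corollary}

In $\cx^2$ these statements leave out no exponent. In higher dimensions, the interval in Theorem~\ref{thm-bdd}(a), Theorem~\ref{thm-test} and Corollary~\ref{cor}(b) is the largest possible, and both endpoints fail:

\begin{theorem}\label{thm-unbdd}
For each $n\geq3$ there is a bounded convex Reinhardt domain $\Omega\subset\cx^n$ with the following property. If $1<p\leq p_n'$ or $p_n\leq p<\infty$, and $\omega_1,\omega_2$ are positive and continuous on $(\cx\setminus\{0\})^n$, then $\Bp_\Omega$ is not bounded from $L^p(\Omega,\omega_1)$ to $A^p(\Omega,\omega_2)$.
\end{theorem}

\subsection{The Bergman projection}
The operator $\Bp_\Omega$ is the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$. Estimates in $L^p(\Omega,\omega)$ are understood to hold on $L^2(\Omega)\cap L^p(\Omega,\omega)$, and the operator is then extended by density.

After \cite{CZ}, further weighted estimates on $\Ht$ were found by Chen \cite{Chen} and Huo--Wick \cite{HW}. The interval of $L^p$-boundedness was determined for the triangles $\{\abs{z_2}^\gamma<\abs{z_1}<1\}$ by Edholm--McNeal \cite{EM}, and for monomial polyhedra by Bender--Chakrabarti--Edholm--Mainkar \cite{BCEM}. See \cite{CH} for endpoint estimates, \cite{CE} for substitute projections, and \cite{Huo} for other Reinhardt domains. These results rest on kernel formulas or on coverings by model domains. There are domains $\Omega\subset\cx^2$ on which $\Bp_\Omega$ is bounded in $L^p$ only for $p=2$ \cite{Zey,EM}, and Theorem~\ref{thm-bdd} applies to them too. For smooth convex domains of finite type, boundedness for all $1<p<\infty$ is known \cite{MS}; Corollary~\ref{cor}(b) needs neither hypothesis.

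For radial weights on the disc, the necessity of the condition analogous to \eqref{eq-test} is due to Dostani\'c, and its sufficiency follows from the work of Pel\'aez--R\"atty\"a and Li--Wang (see \cite{LW}). We do not know of an earlier result of this kind for general Reinhardt domains.

\subsection{Reinhardt domains}\label{sec-log}
Write $z_j=e^{x_j+i\phi_j}$. This identifies $\Omega\setminus\{\delta=0\}$ with $D\times\T^n$, where $D\subset\rl^n$ is open, convex and contains no line. Since $dV=\delta^2dx\,d\phi$, the correspondence
\begin{equation}\label{eq-iso}
f\longmapsto F=z_1\cdots z_n\, f
\end{equation}
is an isometry of $L^p(\Omega,\delta^{p-2})$ onto $L^p(D\times\T^n)$ for every $p$. Put
\[
J(\xi)=\int_De^{\xi\cdot x}dx,\qquad\Gamma=\{\xi\in\rl^n:J(\xi)<\infty\},\qquad\one=(1,\dots,1).
\]
The set $\Gamma$ is the open convex cone of those $\xi$ which are negative on all nonzero recession directions of $D$. The monomials $z^\alpha$, $\alpha\in\mathcal A$, form an orthogonal basis of $A^2(\Omega)$, and correspond to $e^{k\cdot(x+i\phi)}$ with $k=\alpha+\one\in\Gamma\cap\Z^n$. Hence $\Bp_\Omega$ corresponds to the operator $P$ which acts on Fourier coefficients in $\phi$ by
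\begin{equation}\label{eq-P}
\widehat{PF}(x,k)=\frac{e^{k\cdot x}}{J(2k)}\int_De^{k\cdot y}\widehat F(y,k)\,dy\quad(k\in\Gamma),\qquad \widehat{PF}(x,k)=0\quad(k\notin\Gamma).
\end{equation}

Thus $P$ is a periodic version of the Bergman projection of the tube $D+i\rl^n$. For the tube over the Lorentz cone, $(p_n',p_n)$ is known to be the exact interval of boundedness. Necessity is due to B\'ekoll\'e--Bonami \cite{BB}. Sufficiency was obtained by Bonami--Nana \cite{BN}, who combined the frequency decomposition of \cite{BBPR,BBGR} with the decoupling theorem of Bourgain--Demeter \cite{BD}. We follow that plan. Since a general $D$ has neither symmetries nor curvature, we need a decoupling inequality for arbitrary convex bodies (Proposition~\ref{prop-dec}) and an estimate for the Laplace transform on arbitrary convex sets (Lemma~\ref{lem-laplace}).

Section~\ref{sec-unbdd} proves Theorem~\ref{thm-unbdd} by scaling. Section~\ref{sec-dec} is devoted to decoupling, and Section~\ref{sec-model} to estimates on $D\times\T^n$. Theorems~\ref{thm-bdd} and~\ref{thm-test} are deduced in Section~\ref{sec-main}, and Corollary~\ref{cor} in Section~\ref{sec-cor}.

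\section{Proof of Theorem~\ref{thm-unbdd}}\label{sec-unbdd}
We use the following result of \cite{BB} (see also the introduction of \cite{BBGRS}): for $n\geq3$, the Bergman projection of the tube over the Lorentz cone in $\rl^n$ is unbounded on $L^p$ if $p\notin(p_n',p_n)$.

The circular cone $\mathcal C=\{y:y_1+\dots+y_n>\abs y/2\}$ is linearly equivalent to the Lorentz cone, and $\mathcal C+[0,\infty)^n\subset\mathcal C$. Therefore
\[
\Omega=\{z\in\cx^n:(1-\abs{z_1},\dots,1-\abs{z_n})\in\mathcal C\}
\]
is a bounded convex Reinhardt domain. As $1-e^{x_j}\leq-x_j$, with equality to first order at $0$, the dilates $RD$ increase to $-\mathcal C$ when $R\to\infty$.

Suppose that the weighted estimate holds. Let $u,v$ be continuous functions with compact support in the tube $-\mathcal C+i\rl^n$, and write $\zeta=x+i\phi$. For large $R$, the functions $u(R\zeta)$ and $v(R\zeta)$ live on $D\times\T^n$ near $\zeta=0$, where the weights are comparable to $1$. Testing \eqref{eq-P} on them gives
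\begin{equation}\label{eq-scaled}
\abs{\iint K_R(\zeta,\zeta')u(\zeta')\overline{v(\zeta)}}\leq C\norm u_p\norm v_q,
\qquad K_R(\zeta,\zeta')=\frac1{(2\pi R)^n}\sum_{\xi\in R^{-1}\Z^n}\frac{e^{\xi\cdot(\zeta+\overline{\zeta'})}}{J_R(2\xi)}.
\end{equation}
Here $C$ is independent of $u,v,R$, we have put $J_R(\xi)=\int_{RD}e^{\xi\cdot x}dx$, and $1/\infty=0$.

Define $J_\infty$ in the same way with $-\mathcal C$. We have $J_R\leq J_\infty$, and $J_\infty$ is continuous on the open set where it is finite. With Fatou's lemma this gives $1/J_R(\xi_R)\to1/J_\infty(\xi)$ whenever $\xi_R\to\xi$. For $\zeta,\zeta'$ in the supports and $R$ large, $RD$ contains a ball of fixed radius about $\operatorname{Re}(\zeta+\zeta')/2$, so the summands are $O(e^{-c\abs\xi})$. Hence the Riemann sums $K_R$ converge boundedly to
\[
\frac1{(2\pi)^n}\int_{\rl^n}\frac{e^{\xi\cdot(\zeta+\overline{\zeta'})}}{J_\infty(2\xi)}\,d\xi,
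\]
which is the Bergman kernel of the tube. By \eqref{eq-scaled} the Bergman projection of the tube is bounded on $L^p$, a contradiction.\qed

\section{Decoupling for convex bodies}\label{sec-dec}
The \emph{spectrum} of a function is the support of its Fourier transform, and $\ball$ is the closed unit ball of $\rl^d$. Constants may depend on the dimension, the exponents and $\eps>0$, but never on the convex body.

\subsection{Macbeath regions}
Let $K\subset\rl^d$ be a convex body, and let $\cL_K$ be the set of nonzero affine functions $\ell\geq0$ on $K$. We write $\ell'$ for the gradient. For interior points $\xi,\eta$ put
\begin{gather*}
M_K(\xi)=(K-\xi)\cap(\xi-K)=\{y:\abs{\ell'\cdot y}\leq\ell(\xi)\text{ for all }\ell\in\cL_K\},\\
M_K^\lambda(\xi)=\xi+\lambda M_K(\xi),\qquad \dist_K(\xi,\eta)=\sup_{\ell\in\cL_K}\abs{\log\frac{\ell(\xi)}{\ell(\eta)}}.
\end{gather*}
These are the Macbeath regions and the Thompson metric of $K$. Let $\cN_K(\xi,t)$ be the closed ball of radius $t$ in this metric, and let $\Lambda_K(\xi)$ be the least $\lambda$ with $K\subset M^\lambda_K(\xi)$. We need three standard facts.

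\smallskip
(G1) Directly from the definitions, $M_K^{1-e^{-t}}(\xi)\subset\cN_K(\xi,t)\subset M_K^{e^t-1}(\xi)$. For $\eta$ in this ball, $M_K(\xi)\subset e^tM_K(\eta)$ and $\Lambda_K(\eta)\leq2e^t\Lambda_K(\xi)$. By comparing volumes, a ball of radius $t$ contains at most $C(s,t)$ points which are $s$-separated.

(G2) There is $\ell_\xi\in\cL_K$ with $\ell_\xi(\xi)=1$ such that
\[
\ell(\eta)\leq(d+1)\ell(\xi)\ell_\xi(\eta)\qquad(\ell\in\cL_K,\ \eta\in K).
\]
Indeed, let $\ell_\xi$ be the centroid of the $d$-dimensional convex body $\{\ell\in\cL_K:\ell(\xi)=1\}$. Along with $\ell$, this body contains $\ell_\xi-(\ell-\ell_\xi)/d$. Taking also $\ell=1$, we see that each $\eta\in K$ lies in $M_K^{(d+1)\ell_\xi(\eta)}(\xi)$.

(G3) Let $t\leq3$ and $0<\lambda\leq\frac14$. There are at most $C(\lambda)$ points $\xi_j\in\cN_K(\xi,t)$ and functions $\psi_j$, with spectrum in $M_K^\lambda(\xi_j)$ and $\norm{\psi_j}_1\leq C(\lambda)$, such that $\sum\widehat\psi_j=1$ on $\cN_K(\xi,t)$. To see this, take bump functions $\varphi_j$ adapted to the John ellipsoids of the $M_K^\lambda(\xi_j)$ along a fine net, and put $\widehat\psi_j=\varphi_j\prod_{i<j}(1-\varphi_i)$.

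\smallskip
A \emph{$\Lambda$-family} in $K$ consists of $1$-separated points $\xi_\theta$ with $\Lambda_K(\xi_\theta)\leq\Lambda$, together with functions $f_\theta\in L^2(\rl^d)$ with spectrum in $M_K^{1/4}(\xi_\theta)$. The sets $M_K^{1/3}(\xi_\theta)$ are disjoint, so the family has at most $(3\Lambda)^d$ members. For $r\geq2$ let $R_r(\Lambda)$ be the least constant such that
\[
\Big\|\sum_\theta f_\theta\Big\|_r^r\leq R_r(\Lambda)\sum_\theta\norm{f_\theta}_2^2
\]
for all $K\subset\rl^d$ and all $\Lambda$-families with $\norm{f_\theta}_\infty\leq1$. Put
\[
\beta_d(r)=\limsup_{\Lambda\to\infty}\frac{\log R_r(\Lambda)}{\log\Lambda}.
\]
This function is finite and nonnegative, and $\beta_d(2)=0$. By H\"older's inequality it is convex, and hence nondecreasing.

\begin{proposition}\label{prop-dec}
If $r\geq2$ and $(d-1)(r-2)<4$, then $\beta_d(r)\leq(d-1)(r-2)/4$.
\end{proposition}

For a ball this is the $\ell^r$ form of the theorem of \cite{BD}. In the plane, a stronger $\ell^2$ inequality for arbitrary convex curves is due to Roy \cite{Roy}; see \cite{LY} for smooth surfaces in $\rl^3$. Our proof borrows the broad--narrow dichotomy of Bourgain--Guth \cite{BG}, the splitting of wave packets by size from Wolff \cite{Wol}, and the comparison of a scale with its square from \cite{BD}. We first pass to a more flexible inequality.

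\begin{lemma}\label{lem-flex}
Let $r>2$. Suppose that $\Lambda_K(\eta_\tau)\leq\Lambda$, that each ball of radius $1$ contains $\eta_\tau$ for at most $A$ indices $\tau$, and that $g_\tau$ has spectrum in $\cN_K(\eta_\tau,3)$. Then
\[
\Big\|\sum g_\tau\Big\|_r^r\lesssim_A\Lambda^{\beta_d(r)+\eps}\sum\norm{g_\tau}_r^r.
\]
\end{lemma}
\begin{proof}
Split each $g_\tau$ by (G3), and sort the new centers into $O_A(1)$ sets which are $1$-separated. For each set, consider the operator $(u_\theta)\mapsto\sum\psi_\theta*u_\theta$. On indicator functions it is bounded from $\ell^t(L^t)$ to $L^t$ by $CR_t(C\Lambda)^{1/t}$, for each $t\geq2$. Apply the restricted-type form of the Marcinkiewicz theorem with two exponents close to $r$, and use the continuity of $\beta_d$.
\end{proof}

\subsection{Passing to a coarser scale}
The inequalities above are affinely invariant. After a linear map we may assume that $K$ is \emph{normalized}, meaning that $c+\ball\subset K\subset c+d\ball$ for some $c$. For a $\Lambda$-family write $\ell_\theta=\ell_{\xi_\theta}$ and, if $\ell_\theta'\neq0$, $\nu_\theta=\ell_\theta'/\abs{\ell_\theta'}$. Since $\ball\subset\Lambda M_K(\xi_\theta)$, and by (G2),
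\begin{equation}\label{eq-depth}
\abs{\ell_\theta'}\leq\Lambda,\qquad\Lambda_K(\xi_\theta)\lesssim1+\abs{\ell_\theta'}.
\end{equation}

Let $2\leq\rho\leq\Lambda$ and $K_\rho=K+\rho^{-1}\ball$. To \emph{group the family at scale $\rho$}, choose among the $\xi_\theta$ a maximal set $\{\eta_\tau\}$ which is $1$-separated in $K_\rho$. Assign each $\theta$ to one $\tau$ with $\dist_{K_\rho}(\xi_\theta,\eta_\tau)<1$. Then $f_\tau=\sum_{\theta\in\tau}f_\theta$ has spectrum in $\cN_{K_\rho}(\eta_\tau,2)$. Moreover $\rho^{-1}\ball\subset M_{K_\rho}(\eta_\tau)$, so $\Lambda_{K_\rho}(\eta_\tau)\lesssim\rho$. If $\abs{\ell'_\theta}\geq\rho$, then
\begin{equation}\label{eq-support}
\ell=1+\rho\ell_\theta/\abs{\ell_\theta'}\quad\text{satisfies}\quad\ell\in\cL_{K_\rho},\quad\ell'=\rho\nu_\theta,\quad\ell(\xi_\theta)\leq2.
\end{equation}

\begin{lemma}\label{lem-group}
Each group $\tau$ is a $(C\Lambda/\rho)$-family in a convex body $K^\tau\subset K$ such that $M_{K^\tau}(\xi_\theta)=M_K(\xi_\theta)$ for $\theta\in\tau$.
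\end{lemma}
\begin{proof}
Let $K^\tau$ be the convex hull of the sets $M_K^1(\xi_\theta)$, $\theta\in\tau$. These Macbeath regions are unchanged, and distances do not decrease. For $\theta\in\tau$, the function $\ell_\theta+\abs{\ell_\theta'}/\rho$ belongs to $\cL_{K_\rho}$ and is at most $2\Lambda/\rho$ at $\xi_\theta$. It is therefore at most $2e^2\Lambda/\rho$ at all centers of the group, and at most twice that on $K^\tau$. Now apply the last assertion of (G2).
\end{proof}

\begin{lemma}\label{lem-narrow}
Let $d\geq2$, $r>2$, and let $v$ be a unit vector. Consider only those groups $\tau$ which contain some $\theta$ with $\abs{\ell_\theta'}\geq\rho$ and $\abs{\nu_\theta\cdot v}\leq3(d+1)/\rho$. If $g_\tau$ has spectrum in $\cN_{K_\rho}(\eta_\tau,3)$, then
\[
\Big\|\sum g_\tau\Big\|_r^r\lesssim\rho^{\beta_{d-1}(r)+\eps}\sum\norm{g_\tau}_r^r.
\]
\end{lemma}
\begin{proof}
Fix $\tau$ and take $\ell$ from \eqref{eq-support}, so that $\ell(\eta_\tau)\lesssim1$ and $\abs{\ell'\cdot v}\lesssim1$. Let $\ell_\tau$ be given by (G2) for $K_\rho$ and $\eta_\tau$. Then $\abs{\ell_\tau'}\leq\rho$. Choose a signed coordinate vector $w$ with $\ell'\cdot w\geq\rho/\sqrt d$. As $t$ runs over $[0,5\sqrt d]$, the number $Y=(\ell_\tau+t\ell)'\cdot w$ takes all values in $[2\rho,4\rho]$. If $\abs{\ell_\tau'\cdot v}\geq1$, choose such a value for which $s=\ell_\tau'\cdot v/Y$ is plus or minus a power of $2$; then $\frac1{4\rho}\leq\abs s\leq\frac12$. Otherwise put $s=t=0$.

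In both cases $\abs{(\ell_\tau+t\ell)'\cdot(v-sw)}\lesssim1$. Adding to $\ell_\tau+t\ell$ a suitable affine function with values in $[0,C]$ on $K_\rho$, we obtain $\tilde\ell_\tau$ with
\[
\tilde\ell_\tau\geq\ell_\tau\text{ on }K_\rho,\qquad\tilde\ell_\tau(\eta_\tau)\lesssim1,\qquad\tilde\ell_\tau'\cdot(v-sw)=0.
\]
There are $O(\log\rho)$ pairs $(s,w)$, so we may assume that the pair is the same for all $\tau$.

Let $\pi$ be the orthogonal projection onto $(v-sw)^\perp$. It increases neither distances nor the quantity $\Lambda_{K_\rho}$, and $\tilde\ell_\tau$ descends to an element of $\cL_{\pi K_\rho}$. If $\pi\eta_\tau$ and $\pi\eta_{\tau'}$ are at distance at most $2$ in $\pi K_\rho$, then $\ell_\tau(\eta_{\tau'})\leq\tilde\ell_\tau(\eta_{\tau'})\lesssim1$, and likewise with $\tau,\tau'$ exchanged. By (G2), $\dist_{K_\rho}(\eta_\tau,\eta_{\tau'})\lesssim1$. Hence Lemma~\ref{lem-flex} applies in $\pi K_\rho$ with $A\lesssim1$. Use it on each hyperplane parallel to $(v-sw)^\perp$ and integrate.
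\end{proof}

\subsection{Two estimates for transverse pieces}
Let $m=d-1\geq1$. Fix $N\geq2$ and tile $\rl^d$ by cubes $\Delta$ of side $N$. Given $\rho$, put
\[
\norm F_*^2=\sup_y\rho^{-d}\int_{y+\rho\ball}\abs F^2.
\]
The next lemma is a Lipschitz version of the multilinear restriction theorem of Bennett--Carbery--Tao \cite{BCT}, proved in the manner of Guth \cite{Gu}.

\begin{lemma}\label{lem-multi}
There is $\kappa=\kappa(d,N,\eps)\in(0,1/N)$ with the following property. Let $\nu_1,\dots,\nu_d$ be unit vectors with $\abs{\det(\nu_j)}\geq N^{-d}$, and let $F_j\in L^2$ have spectrum in $(d+1)\ball$. Suppose that any two points $\xi,\xi'$ of the spectrum of $F_j$ satisfy
\begin{equation}\label{eq-lip}
\abs{\nu_j\cdot(\xi-\xi')}\leq\kappa\abs{\xi-\xi'}+50/\rho.
\end{equation}
Then
\[
\sum_\Delta\min_j\norm{F_j}_{L^\infty(\Delta)}^{2+2/m}\lesssim_N\rho^\eps\max_j\norm{F_j}_*^{2/m}\max_j\norm{F_j}_2^2.
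\]
\end{lemma}
\begin{proof}
Use the $\nu_j$ as coordinate vectors in physical space. Take a function $w\approx\prod(1+\abs{y_i})^{-2}$ with spectrum in $\ball$, and put $w_s=s^{-d}w(\cdot/s)$ and $G_{j,s}=\abs{F_j}^2*w_s$. Let $s'=s/\kappa\leq\rho$. By \eqref{eq-lip}, the $j$th coordinate is $O_N(1/s')$ on the spectrum of $G_{j,s}$. On a cube $X$ of side $s'$ and center $c$ we therefore have
\[
G_{j,s}(y)\lesssim_N U_j(y):=\frac1{s'}\int_\rl\frac{G_{j,s}(y_1,\dots,y_{j-1},t,y_{j+1},\dots,y_d)}{(1+\abs{t-c_j}/s')^{2}}\,dt.
\]
The function $U_j$ does not depend on $y_j$. Since $w_s*w_{s'}\lesssim w_{s'}$, its mean over $X$ is $\lesssim\inf_XG_{j,s'}$. Applying the Loomis--Whitney inequality on each cube of a tiling gives
\[
\int\prod_jG_{j,s}^{1/m}\leq C_N\int\prod_jG_{j,s/\kappa}^{1/m},
\]
with $C_N$ independent of $\kappa$. Choose $\kappa$ with $C_N\leq\kappa^{-\eps}$, and iterate from $s=1$ until $\kappa\rho<s\leq\rho$. At the start, $\sup_\Delta\abs{F_j}^2\lesssim_N\inf_\Delta G_{j,1}$. At the end, $\norm{G_{j,s}}_\infty\lesssim_N\norm{F_j}_*^2$ and $\norm{G_{j,s}}_1\lesssim_N\norm{F_j}_2^2$. Estimate one factor in $L^\infty$ and the other $m$ by H\"older's inequality.
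\end{proof}

\begin{lemma}\label{lem-count}
Let $\ball\subset K\subset d\ball$ and $\rho=\Lambda^{1/2}$, and take a $\Lambda$-family with $\abs{\ell_\theta'}\geq\Lambda/N$ for all $\theta$. Let $Q$ run over the cubes of side $2/\rho$ centered on $\rho^{-1}\Z^d$, and let $Z_Q$ be the number of sets $M_K^{1/4}(\xi_\theta)$ which meet $Q$. Then $\sum_QZ_Q^2\lesssim N\rho^m$.
\end{lemma}
\begin{proof}
Let $H_K$ be the support function of $K$, and put $\Psi(\zeta)=\log\int e^{\zeta\cdot w-H_K(w)}dw$ on the interior of $K$. Let $\Pi=(K-\zeta)^\circ$ be the polar body and $H$ its gauge. The gradient and Hessian of $\Psi$ at $\zeta$ are the mean and covariance of the probability measure $e^{-H(w)}dw/(d!\abs\Pi)$. The mean of $H$ is $d$ and $\Pi\subset\Lambda_K(\zeta)\ball$, so $\abs{\nabla\Psi}\leq d\Lambda_K(\zeta)$. The density is $\gtrsim1/\abs\Pi$ on $\Pi$, which contains $0$, and the quadratic mean of an affine function on a convex body is comparable to its maximum modulus. Therefore
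\[
\nabla^2\Psi(\zeta)y\cdot y\gtrsim\max_{w\in\Pi}\abs{w\cdot y}^2,
\]
and the right side is the square of the gauge of $M_K(\zeta)$.

Put $S=\bigcup M_K^{1/3}(\xi_\theta)$ and $W=\det(\nabla^2\Psi+\Lambda I)$. The map $\zeta\mapsto\nabla\Psi(\zeta)+\Lambda\zeta$ is injective and sends $S$ into $C\Lambda\ball$, so $\int_SW\lesssim\Lambda^d$. Let $E_\theta=M_K(\xi_\theta)\cap\rho^{-1}\ball$. The Hessian bound gives $W^{1/2}\gtrsim1/\abs{E_\theta}$ on $M_K^{1/3}(\xi_\theta)$. If $\theta$ is counted in $Z_Q$, then $M_K^{1/3}(\xi_\theta)\cap2Q$ contains a translate of $E_\theta/12$. Consequently
\[
Z_Q^2\lesssim\Big(\int_{S\cap2Q}W^{1/2}\Big)^2\leq\abs{S\cap2Q}\int_{S\cap2Q}W.
\]
Since $\ell_\theta\leq2$ on $M_K^{1/3}(\xi_\theta)$, the set $S\cap2Q$ lies within $2N/\Lambda$ of the boundary of the convex set $K\cap2Q$. Its volume is thus $\lesssim N\rho^{-m-2}$. Summing over $Q$ gives the bound $N\rho^{2d-m-2}=N\rho^m$.
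\end{proof}

\subsection{Proof of Proposition~\ref{prop-dec}}
If $d=1$, a $\Lambda$-family has $O(1+\log\Lambda)$ members, so $\beta_1=0$. Let $d\geq2$, and assume the result in dimension $m=d-1$. By convexity it is enough to prove that $\beta_d\leq1$ on $(2,2+4/m)$. If this fails, the interval contains an $r$ at which $\beta:=\beta_d(r)>1$ and the derivative $\mu=\beta_d'(r)\geq0$ exists. Fix $\gamma>0$ with $1+8\gamma/m<\beta$, and then $u\in(0,r-2)$ with
\begin{equation}\label{eq-diff}
\beta_d(r\pm u)\leq\beta\pm\mu u+\gamma u/2.
\end{equation}
Next fix $\eps>0$ and $b$ such that
\[
\max\Big\{\beta-\frac{\gamma u}4,\ \frac{1+8\gamma/m+\beta}2\Big\}+2\eps<b<\beta.
\]
We will prove that, for every $N\geq2$ and $\Lambda\geq N^2$,
\begin{equation}\label{eq-rec}
R_r(\Lambda)\leq CN^{1+\eps}R_r(C\Lambda/N)+C_N\Lambda^b,
\end{equation}
with $C$ independent of $N$. As $b>1+\eps$, we can then choose $N$ with $CN^{1+\eps}(C/N)^b\leq\frac12$. Iteration gives $R_r(\Lambda)\lesssim\Lambda^b$, which contradicts $b<\beta$.

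Take a $\Lambda$-family with $\norm{f_\theta}_\infty\leq1$ and $\ball\subset K\subset d\ball$, and put $E=\sum\norm{f_\theta}_2^2$. By \eqref{eq-depth}, the members with $\abs{\ell_\theta'}<\Lambda/N$ form a $(C\Lambda/N)$-family. They are accounted for by the first term of \eqref{eq-rec}, and we discard them. Let $f$ be the sum of the others.

\smallskip
\emph{Step 1: narrow cubes.} Group the family at scale $N$. With $\kappa$ from Lemma~\ref{lem-multi}, divide the unit sphere into $O_N(1)$ sets $\omega$ of diameter at most $\kappa$, and pick $\nu_\omega\in\omega$. Let $f_{\tau,\omega}$ be the sum of the $f_\theta$ with $\theta\in\tau$ and $\nu_\theta\in\omega$. The number $Z$ of pairs $(\tau,\omega)$ is $O_N(1)$. Call a pair \emph{significant} for $\Delta$ if $\norm{f_{\tau,\omega}}_{L^r(\Delta)}\geq\norm f_{L^r(\Delta)}/(2Z)$. Call $\Delta$ \emph{narrow} if some unit vector $v$ satisfies $\abs{\nu_\omega\cdot v}\leq1/N$ for all significant pairs.

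We have $\norm f_{L^r(\Delta)}\leq2\norm{\sum'f_\tau}_{L^r(\Delta)}$, where the sum is over those $\tau$ which occur in a significant pair. Let $\chi$ be a Schwartz function with spectrum in $\ball/100$ and $\abs\chi\geq1$ on $[-1,1]^d$, and let $\chi_\Delta$ be the translate of $\chi(\cdot/N)$ to the center of $\Delta$. On a narrow cube, Lemma~\ref{lem-narrow} applies to $\sum'\chi_\Delta f_\tau$. Since $\beta_{d-1}(r)\leq1$, we find with Lemma~\ref{lem-group} that
\[
\sum_{\Delta\text{ narrow}}\norm f^r_{L^r(\Delta)}\lesssim N^{1+\eps}\sum_\Delta\sum_\tau\norm{\chi_\Delta f_\tau}_r^r\lesssim N^{1+\eps}R_r(C\Lambda/N)E.
\]

If $\Delta$ is not narrow, we can successively choose $d$ significant pairs whose vectors $\nu_1,\dots,\nu_d$ each have distance at least $1/N$ from the span of the previous ones. From now on constants may depend on $N$. There are $O(1)$ possible $d$-tuples, so it suffices to fix one, with functions $F_j=f_{\tau_j,\omega_j}$, and to prove
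\begin{equation}\label{eq-broad}
\sum_{a\in2^{\Z}}a^r\,\#\mathcal D_a\lesssim\Lambda^bE,\qquad\mathcal D_a=\{\Delta:a<\min_j\norm{F_j}_{L^r(\Delta)}\leq2a\}.
\end{equation}
We will use Bernstein's inequality $\sum_\Delta\norm F^t_{L^\infty(\Delta)}\lesssim\norm F_t^t$ for functions with spectrum in $(d+1)\ball$.

\smallskip
\emph{Step 2: large and small $a$.} By \eqref{eq-diff},
\[
a^r\,\#\mathcal D_a\lesssim a^{\mp u}\norm{F_1}_{r\pm u}^{r\pm u}\lesssim(\Lambda^\mu/a)^{\pm u}\Lambda^{\beta+\gamma u/2+\eps}E.
\]
Thus the values $a\geq\Lambda^{\mu+\gamma}$ and $a\leq\Lambda^{\mu-\gamma}$ contribute $O(\Lambda^{\beta-\gamma u/2+\eps}E)$ to \eqref{eq-broad}.

\smallskip
\emph{Step 3: the remaining $O(\log\Lambda)$ values of $a$.} Group the members of each $F_j$ in $K$ at scale $\rho=\Lambda^{1/2}$, say $F_j=\sum_\sigma F_{j,\sigma}$. By Lemma~\ref{lem-group},
\[
S:=\max_j\sum_\sigma\norm{F_{j,\sigma}}_r^r\lesssim\rho^{\beta+\eps}E.
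\]
By (G3) there are $\psi_\sigma$, bounded in $L^1$ and with spectrum in $\cN_{K_\rho}(\eta_\sigma,3)$, such that $F_{j,\sigma}=\psi_\sigma*F_{j,\sigma}$. Put $\lambda=a\rho^{-\mu-\gamma}$ and write $F_j=F_j^\flat+F_j^\sharp$, where
\[
F_j^\flat=\sum_\sigma\psi_\sigma*\big(F_{j,\sigma}1_{\{\abs{F_{j,\sigma}}\leq\lambda\}}\big),\qquad F_j^\sharp=\sum_\sigma\psi_\sigma*\big(F_{j,\sigma}1_{\{\abs{F_{j,\sigma}}>\lambda\}}\big).
\]
Lemma~\ref{lem-flex} and \eqref{eq-diff} give
\[
\|F_j^\flat\|_{r+u}^{r+u}\lesssim\rho^{\beta_d(r+u)+\eps}\lambda^uS\leq a^u\rho^{\beta-\gamma u/2+\eps}S.
\]
So the cubes with $\|F_j^\flat\|_{L^r(\Delta)}>a/2$ for some $j$ contribute $O(\rho^{\beta-\gamma u/2+\eps}S)$ to $a^r\,\#\mathcal D_a$.

On the other cubes of $\mathcal D_a$ we have $\|F_j^\sharp\|_{L^r(\Delta)}\geq a/2$ for all $j$, and we use Lemma~\ref{lem-multi}. Each $\eta_\sigma$ is a point $\xi_\theta$ with $\abs{\ell_\theta'}\geq\Lambda/N\geq\rho$ and $\abs{\nu_\theta-\nu_j}\leq\kappa$. By \eqref{eq-support}, $\nu_\theta\cdot(\xi-\xi')\leq2e^3/\rho$ for $\xi\in\cN_{K_\rho}(\eta_\sigma,3)$ and $\xi'\in K_\rho$. This implies \eqref{eq-lip} for $F_j^\sharp$.

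The spectra of the $\psi_\sigma$ have bounded overlap, even after we add $\ball/(100\rho)$ to them. Hence $\|F_j^\sharp\|_2^2\lesssim\lambda^{2-r}S$. Applying Plancherel's theorem after multiplication by a translate of $\chi(\cdot/\rho)$, we also get $\|F_j^\sharp\|_*^2\lesssim\sum_\sigma\norm{F_{j,\sigma}}_*^2$. Here we used that $\norm\cdot_*$ is translation invariant and monotone in the modulus. Now split $F_{j,\sigma}$ by a smooth partition of unity in frequency, subordinate to the cubes $Q$ of Lemma~\ref{lem-count}. The piece belonging to $Q$ is bounded by $CZ_{Q,\sigma}$, where $Z_{Q,\sigma}$ counts only the $\theta\in\sigma$. The same orthogonality argument gives
\[
\|F_j^\sharp\|_*^2\lesssim\sum_\sigma\sum_QZ_{Q,\sigma}^2\leq\sum_QZ_Q^2\lesssim\rho^m.
\]
By Lemma~\ref{lem-multi}, the cubes in question contribute to $a^r\,\#\mathcal D_a$ at most a constant times
\[
\rho^{1+\eps}a^{-2/m}(a/\lambda)^{r-2}S\leq\rho^{1+\eps}\rho^{-4(\mu-\gamma)/m}\rho^{4(\mu+\gamma)/m}S=\rho^{1+8\gamma/m+\eps}S.
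\]
By the choice of $b$, these estimates prove \eqref{eq-broad}, and hence \eqref{eq-rec}.\qed

\subsection{The conical case}
If all centers lie in a half-size copy of $K$, one dimension is gained. The iteration below adapts the passage from a sphere to a cone in \cite{PS,BD}.

\begin{proposition}\label{prop-cone}
Let $d\geq2$, $r>2$ and $0\in K$. For every $\Lambda$-family in $K$ with $2\xi_\theta\in K$ for all $\theta$,
\[
\Big\|\sum f_\theta\Big\|_r^r\lesssim\Lambda^{\beta_{d-1}(r)+\eps}\sum\norm{f_\theta}_r^r.
\]
\end{proposition}
\begin{proof}
Let $N$ be large. We first consider a different class of $\Lambda$-families: those for which $\xi_\theta\in12NM_K(\xi_\theta)$, and $K$ lies in a slab $\{s\leq t\leq s(1+3/N)\}$ with $t$ linear and $s>0$. Let $T(\Lambda)$ be the best constant in $\norm{\sum f_\theta}_r^r\leq T(\Lambda)\sum\norm{f_\theta}_r^r$ for this class.

Normalize $K$ by a linear map. The slab condition forces $\abs c\geq N/3$. Let $\Lambda\geq12N^2$. The members with $\abs{\ell_\theta'}<\Lambda/N$ form a $(C\Lambda/N)$-family. For the others, $\abs{\ell_\theta'\cdot\xi_\theta}\leq12N$ gives $\abs{\nu_\theta\cdot\xi_\theta}\leq1$, so $\abs{\nu_\theta\cdot c}\leq d+1$. Thus Lemma~\ref{lem-narrow} applies to all their groups at scale $N$, with $v=c/\abs c$. By Lemma~\ref{lem-group}, each group again belongs to the class. We obtain
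\[
T(\Lambda)\leq CN^{\beta_{d-1}(r)+\eps}\,T(C\Lambda/N),
\]
with $C$ independent of $N$. Fixing $N$ large and iterating, we get $T(\Lambda)\lesssim\Lambda^{\beta_{d-1}(r)+2\eps}$.

Now take a family as in the statement, with $\Lambda\geq2$. Pick one index $\theta_0$ and put $\zeta=\xi_{\theta_0}/\Lambda$. For $\ell\in\cL_K$ and any $\theta$ we have $\ell(0)\leq2\ell(\xi_\theta)$ and $\max_K\ell\leq2\Lambda\ell(\xi_\theta)$, so $\ell(\zeta)\leq4\ell(\xi_\theta)$. By (G2), the centers with $\ell_\zeta(\xi_\theta)\leq8$ lie at bounded distance from $\zeta$. There are $O(1)$ of them, and we discard them.

Split each remaining $f_\theta$ by (G3), with $\lambda=1/(16N)$, into pieces with centers $\xi'\in\cN_K(\xi_\theta,\frac3{10})$. As $\ell(0)\leq3\ell(\xi')$ for all $\ell\in\cL_K$, we have $\xi'\in3M_K(\xi')$. Let $t=\ell_\zeta-\ell_\zeta(0)$. Since $\ell_\zeta(0)\leq2$ and $\ell_\zeta(\xi_{\theta_0})\leq\Lambda$,
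\[
2\leq\tfrac12\ell_\zeta(\xi')\leq t(\xi')\leq2\Lambda^2.
\]
So for one of $O(\log\Lambda)$ fixed values of $s$ we have $s(1+1/N)\leq t(\xi')\leq s(1+2/N)$. Put $K'=K\cap\{s\leq t\leq s(1+3/N)\}$. Since $\abs t\leq\ell_\zeta(\xi')\leq4s$ on $M_K(\xi')$, we get $M_K(\xi')\subset4NM_{K'}(\xi')$. The pieces therefore fall into $O(\log\Lambda)$ collections, each a $(CN\Lambda)$-family of the class already treated. As $\eps$ is arbitrary, the result follows.
\end{proof}

\section{Weighted $L^p$-regularity on $D\times\T^n$}\label{sec-model}
Let $h$ be the support function of $D$. For $\xi\in\Gamma$ choose $x_\xi\in\overline D$ with $\xi\cdot x_\xi=h(\xi)$, and put
\[
g(x,\xi)=h(\xi)-\xi\cdot x,\qquad C_\xi=\{x\in D:g(x,\xi)<1\},\qquad V(\xi)=\abs{C_\xi}.
\]
The cap $C_\xi$ is bounded. For a measurable $w:D\to[0,1]$, let $J_w(\xi)=\int_De^{\xi\cdot x}w\,dx$. For $a\in\rl^n$ define $T_{a,w}$ by
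\begin{equation}\label{eq-T}
\widehat{T_{a,w}F}(x,k)=\frac{e^{(k+a)\cdot x}}{J_w(2k)}\int_De^{(k-a)\cdot y}\widehat F(y,k)\,dy\qquad(k\in\Gamma\cap\Z^n),
\end{equation}
the other coefficients being zero. Thus $P=T_{0,1}$.

\begin{proposition}\label{prop-model}
Suppose that there is $c_0\in(0,1)$ such that, for all $k\in\Gamma\cap\Z^n$ and $x\in D$,
\begin{equation}\label{eq-hyp}
\abs{a\cdot(x-x_k)}\leq c_0^{-1}+(1-c_0)g(x,k),\qquad J_w(2k)\geq c_0J(2k).
\end{equation}
Then $T_{a,w}$ is bounded on $L^p(D\times\T^n)$ for $p_n'<p<p_n$, with a bound depending only on $n$, $p$ and $c_0$.
\end{proposition}

\subsection{Decomposition of the frequencies}
Let $\norm\eta_\xi=\sup\{\eta\cdot(x-y):x,y\in C_\xi\}$, and let $U_\xi$ be the unit ball of this norm. By John's theorem, $\abs{U_\xi}\approx1/V(\xi)$. For $T\geq1$, convexity gives $\{g(\cdot,\xi)<T\}\subset x_\xi+T(C_\xi-x_\xi)$. Hence, for each $c>0$,
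\begin{equation}\label{eq-cap}
\int_De^{-cg(x,\xi)}dx\approx_cV(\xi),\qquad\abs{\eta\cdot(x-x_\xi)}\leq\norm\eta_\xi(1+g(x,\xi)).
\end{equation}
If $\norm\eta_\xi\leq\frac14$, it follows that $\xi+\eta\in\Gamma$ and
\begin{equation}\label{eq-slow}
\tfrac34(1+g(x,\xi))\leq1+g(x,\xi+\eta)\leq\tfrac32(1+g(x,\xi)).
\end{equation}
In particular, the norms at $\xi$ and $\xi+\eta$ agree up to a factor $2$.

Let $\eps_0>0$ be small, depending on $n$ and $c_0$. Choose a maximal set $\mathcal K\subset\Gamma\cap\Z^n$ for which the sets $k+\eps_0U_k$, $k\in\mathcal K$, are disjoint. The sets $k+5\eps_0U_k$ then cover $\Gamma\cap\Z^n$. For a dimensional constant $C_n$, each $Q_k=k+C_n\eps_0U_k$ meets $O(1)$ of the others, and we may assume $Q_k\subset k+U_k/20$. As in (G3), we obtain smooth $\chi_k,\tilde\chi_k$ supported in $Q_k$, with $\tilde\chi_k\chi_k=\chi_k$ and $\sum\chi_k=1$ on $\Gamma\cap\Z^n$. Their derivatives are bounded uniformly in coordinates in which $U_k$ is normalized.

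\subsection{The Laplace transform}
The following quantity measures how close $x$ is to the boundary of $D$, as seen from the cap $C_\xi$:
\[
\Theta(x,\xi)=\sup\Big\{\frac{\ell(y)}{\ell(x)(1+g(y,\xi))}:\ y\in D,\ \ell\text{ affine and positive on }D\Big\}.
\]

\begin{lemma}\label{lem-laplace}
Let $0\leq s<\frac12$ and $c>0$. The kernel $\Theta(x,\xi)^se^{-cg(x,\xi)}$ defines an operator from $L^2(\Gamma)$ to $L^2(D)$ of norm at most $C(n,s,c)$. Consequently, for $b_k\geq0$,
\begin{equation}\label{eq-laplace}
\int_D\Big(\sum_{k\in\mathcal K}\Theta(x,k)^se^{-cg(x,k)}b_k\Big)^2dx\lesssim\sum_{k\in\mathcal K}V(k)b_k^2.
\end{equation}
\end{lemma}

The case $s=0$ is closely related to the Hilbert matrix of a convex set, studied by Bampouras \cite{Bam}, and we claim no novelty for it. What we need is the gain $\Theta^s$ for all $s<\frac12$.

\begin{proof}
By \eqref{eq-slow}, we get \eqref{eq-laplace} by applying the first assertion, with $c/2$ in place of $c$, to $\sum b_kV(k)1_{k+\eps_0U_k}$. To prove the first assertion we may assume that $D$ is bounded. Indeed, for fixed $\xi\in\Gamma$, intersecting $D$ with a large ball does not change $h(\xi)$, and Fatou's lemma applies as the ball grows.

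\smallskip
\emph{One variable.} Let $\varphi$ be a bounded convex function on a bounded open interval $I$, let $\varphi^*$ be its Legendre transform, and put $\gamma(t,\sigma)=\varphi(t)+\varphi^*(\sigma)-t\sigma$ on $I\times\rl$. In each variable, $\gamma$ is convex with infimum $0$. Let $A(\sigma)$ and $B(t)$ be the lengths of $\{\gamma(\cdot,\sigma)<1\}$ and $\{\gamma(t,\cdot)<1\}$. The corresponding intervals at height $T\geq1$ are at most $T$ times as long. We have
\begin{equation}\label{eq-rect}
\gamma(t',\sigma)+\gamma(t,\sigma')=\gamma(t,\sigma)+\gamma(t',\sigma')+(t'-t)(\sigma'-\sigma).
\end{equation}
Let $\gamma(t,\sigma)<T$, and choose $\sigma'$ with $\gamma(t,\sigma')<1$ and $\abs{\sigma'-\sigma}\geq B(t)/3$. By \eqref{eq-rect}, $t$ lies within $6T/B(t)$ of an endpoint of $\{\gamma(\cdot,\sigma)<T\}$. As $s+\frac12<1$, it follows that
\[
\int_{\{\gamma(\cdot,\sigma)<T\}}B(t)^{s+1/2}dt\lesssim TA(\sigma)^{1/2-s}.
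\]
Summing over dyadic $T$ gives $\int(AB)^se^{-c\gamma}B^{1/2}dt\lesssim A^{1/2}$. The same argument works with the variables exchanged. By Schur's test, the kernel $(AB)^se^{-c\gamma}$ is bounded from $L^2(\rl)$ to $L^2(I)$, uniformly in $\varphi$.

We also need a bound in the opposite direction:
\begin{equation}\label{eq-inner}
\gamma(t,\sigma)<T,\quad\abs{t'-t}<\frac1{TB(t)}\quad\Longrightarrow\quad t'\in I,\quad\gamma(t',\sigma)\leq\gamma(t,\sigma)+1.
\end{equation}
Indeed, $\abs{\sigma'-\sigma}\leq(T+\gamma(t,\sigma'))B(t)$ for every $\sigma'$. Thus $(t'-t)(\sigma'-\sigma)-\gamma(t,\sigma')\leq1$. Taking the supremum over $\sigma'$ gives \eqref{eq-inner}, because $\varphi^{**}$ equals $\varphi$ on $I$ and is infinite off $\overline I$.

\smallskip
\emph{Several variables.} Write $x_{\leq i}=(x_1,\dots,x_i)$, and similarly $x_{<i}$ and $\xi_{>i}$. Put
\[
h_i(x_{\leq i},\xi_{>i})=\sup\{\xi_{>i}\cdot y:(x_{\leq i},y)\in D\},\qquad g_i=h_{i-1}-h_i-x_i\xi_i.
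\]
Then $h_0=h$, $h_n=0$ and $g=g_1+\dots+g_n$. For fixed $(x_{<i},\xi_{>i})$, the function $g_i$ has the form $\gamma(x_i,\xi_i)$, with $\varphi=-h_i$. Let $A_i,B_i$ be the associated lengths. We claim that
\begin{equation}\label{eq-flag}
\Theta(x,\xi)\leq T^{2n}\prod_iA_iB_i,\qquad T=2+g(x,\xi).
\end{equation}

Let $S=\{g(\cdot,\xi)<T\}$. Its projection $S_i$ to the first $i$ coordinates is $\{g_1+\dots+g_i<T\}$. The fiber of $S_i$ over $x_{<i}$ has length at most $TA_i$. By \eqref{eq-inner}, it contains the interval of radius $1/(TB_i)$ about $x_i$. Given an affine $\ell>0$ on $D$, let $u_i$ be its supremum over the fibers of $S\to S_i$. This is a positive concave function on $S_i$, so $u_{i-1}(x_{<i})\leq T^2A_iB_i\,u_i(x_{\leq i})$. Multiplying these inequalities, we bound $\sup_S\ell/\ell(x)$ by the right side of \eqref{eq-flag}. For $y\in D$, the point $x_\xi+(y-x_\xi)/(1+g(y,\xi))$ lies in $S$, so $\ell(y)/(1+g(y,\xi))\leq\sup_S\ell$. This proves the claim.

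By \eqref{eq-flag}, $\Theta^se^{-cg}\lesssim\prod_i(A_iB_i)^se^{-cg_i/2}$. The $i$th factor depends only on $x_1,\dots,x_i$ and $\xi_i,\dots,\xi_n$. The product is therefore the kernel of a composition of $n$ operators, the $i$th of which replaces $\xi_i$ by $x_i$ and treats the other variables as parameters. Each is bounded on $L^2$ by the one-variable case.
\end{proof}

\subsection{Summation of the pieces}
\begin{lemma}\label{lem-sum}
Let $3<p<p_n$. There are $s<\frac12$ and $C$ such that, for each $x\in D$ and each finite collection of trigonometric polynomials $u_k$ with spectrum in the support of $\chi_k$,
\[
\Big\|\sum_ku_k\Big\|_{L^p(\T^n)}^{p/2}\lesssim\sum_k(1+g(x,k))^C\,\Theta(x,k)^s\norm{u_k}^{p/2}_{L^p(\T^n)}.
\]
\end{lemma}
\begin{proof}
Put $r=p-1$. The condition $p<p_n$ says that $(n-2)(r-2)<4$, so $\beta:=\beta_{n-1}(r)<1$ by Proposition~\ref{prop-dec}. For dyadic $T,L\geq2$, consider those $k$ for which $T/2\leq1+g(x,k)<T$ and $L/2\leq1+\Theta(x,k)<L$. The convex body
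\[
K=2T(D-x)^\circ=\{\xi:h(\xi)-\xi\cdot x\leq2T\}
\]
contains $0$ and $2k$. Moreover,
\begin{equation}\label{eq-compare}
\tfrac14U_k\subset M_K(k)\subset6TU_k,\qquad K\subset4TLU_k.
\end{equation}
The first inclusion follows from \eqref{eq-slow}. For the second, let $k\pm\eta\in K$ and $y\in C_k$. Then $k\cdot(y-x)\geq-1$, so $\abs{\eta\cdot(y-x)}\leq2T+1$. For the third, let $\eta\in K$. The function $2T-\eta\cdot(y-x)$ is positive for $y\in D$, so it is at most $4TL$ on $C_k$.

By \eqref{eq-compare}, $\Lambda_K(k)\lesssim TL$, and $Q_k$ lies in the interior of $M_K^{1/4}(k)$. Since the sets $k+\eps_0U_k$ are disjoint, a comparison of volumes splits our points into $O(T^n)$ sets which are $1$-separated in $K$. Proposition~\ref{prop-cone} also holds for trigonometric polynomials with spectra in the $Q_k$: multiply them by a fixed band-limited Schwartz function dilated by $R$, and let $R\to\infty$.

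Thus the operator which applies the Fourier multiplier $\tilde\chi_k$ to the $k$th function and sums over $k$ maps $\ell^r(L^r)$ to $L^r$, with norm $\lesssim(T^CL^{\beta+\eps})^{1/r}$. It maps $\ell^1(L^\infty)$ to $L^\infty$ with norm $O(1)$. By complex interpolation, it maps $\ell^{p/2}(L^p)$ to $L^p$ with norm $\lesssim(T^CL^{\beta+\eps})^{1/p}$. Raise this to the power $p/2$ and sum over $T,L$ by H\"older's inequality, at the cost of a factor $(TL)^\eps$. Since $\Theta\geq1/(1+g)$, we have $L\lesssim T\Theta$. The lemma follows with $s=(\beta+3\eps)/2$ and $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-model}]
The adjoint of $T_{a,w}$ is $T_{-a,w}$. By duality and interpolation we may therefore assume that $3<p<p_n$. By density we may assume that $F$ has finitely many nonzero Fourier coefficients.

For $k\in\mathcal K$ put $I_k(\xi)=\int_De^{2\xi\cdot(y-x_k)}w(y)\,dy$. Let $\mathcal M_{k,x}$ and $\mathcal M'_{k,y}$ be the operators on $\T^n$ with multipliers
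\[
\chi_k(\xi)e^{(\xi+a)\cdot(x-x_k)}\qquad\text{and}\qquad\tilde\chi_k(\xi)e^{(\xi-a)\cdot(y-x_k)}\frac{V(k)}{I_k(\xi)}.
\]
Then
\[
T_{a,w}F(x,\cdot)=\sum_k\mathcal M_{k,x}f_k,\qquad f_k=\frac1{V(k)}\int_D\mathcal M'_{k,y}F(y,\cdot)\,dy.
\]
Let $\xi=k+\eta$ be complex, with $\norm{\operatorname{Re}\eta}_k+\norm{\operatorname{Im}\eta}_k\leq c_1$. If $c_1=c_1(n,c_0)$ is small, then \eqref{eq-hyp} and \eqref{eq-cap} give, with $c=c_0/2$,
\[
\big|e^{(\xi\pm a)\cdot(x-x_k)}\big|\lesssim e^{-cg(x,k)},\qquad\abs{I_k(\xi)}\geq I_k(k)-Cc_1V(k)\gtrsim V(k).
\]
Choose $\eps_0$ with $C_n\eps_0\leq c_1/2$. Cauchy's estimates then bound all derivatives of the two multipliers, in coordinates in which $U_k$ is normalized. Hence their kernels on $\rl^n$, and so their periodizations, have $L^1$ norms $O(e^{-cg(x,k)})$ and $O(e^{-cg(y,k)})$ respectively.

By \eqref{eq-cap} it follows that $\norm{f_k}_\infty\lesssim\norm F_\infty$. The Cauchy--Schwarz inequality gives
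\[
V(k)\norm{f_k}_2^2\lesssim\sum_{j\in Q_k\cap\Z^n}\int_D|\widehat F(y,j)|^2dy.
\]
The $Q_k$ have bounded overlap, so interpolation yields $\sum V(k)\norm{f_k}_p^p\lesssim\norm F_p^p$. Finally, Lemma~\ref{lem-sum} and \eqref{eq-laplace} give
\[
\norm{T_{a,w}F}_p^p\lesssim\int_D\Big(\sum_k\Theta(x,k)^se^{-cg(x,k)}\norm{f_k}_p^{p/2}\Big)^2dx\lesssim\sum_kV(k)\norm{f_k}_p^p\lesssim\norm F_p^p.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm-bdd} and~\ref{thm-test}}\label{sec-main}
\subsection{Proof of Theorem~\ref{thm-bdd}}
For $a=0$ and $w=1$, condition \eqref{eq-hyp} holds with $c_0=\frac12$. With \eqref{eq-iso}, this gives the estimate in (a). The space $A^p(\Omega,\delta^{p-2})$ is closed: convergence in it is locally uniform off $\{\delta=0\}$, and hence on $\Omega$ by the maximum principle on small polydiscs. So the range of $\Bp_\Omega$ lies in this space. If $f$ belongs to it, then its Laurent expansion shows that $\widehat F(x,k)=c_ke^{k\cdot x}$. These functions lie in $L^p(D)$, so $c_k=0$ for $k\notin\Gamma$. Formula \eqref{eq-P} remains valid on $L^p$ by continuity, and gives $PF=F$. This proves (a).

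For (b), dilate $\Omega$ so that $\delta\leq1$. Then $L^p(\Omega)\subset L^p(\Omega,\delta^{p-2})$, and boundedness follows from (a). Suppose that \eqref{eq-onto} holds. This is condition \eqref{eq-hyp} for $a=0$ and $w=\delta^2$. As in \cite{CZ}, we build a right inverse from a coefficient multiplier followed by a weight. For $f\in A^p(\Omega,\delta^{p-2})$ let $G=\delta^2T_{0,w}F$. Then
\[
\widehat G(x,k)=c_k\frac{J(2k)}{J_w(2k)}\,w(x)e^{k\cdot x},
\]
so $PG=F$. The function on $\Omega$ corresponding to $G$ lies in $L^p(\Omega)$, because
\[
\int\abs G^p\delta^{2-p}dx\,d\phi=\int\abs{T_{0,w}F}^p\delta^{2+p}dx\,d\phi\lesssim\norm F_p^p.
\]

Conversely, suppose that the map is surjective, and let $k=\alpha+\one$ with $\alpha\in\mathcal A$. By the open mapping theorem, $z^\alpha=\Bp_\Omega f$ with $\norm f_{L^p(\Omega)}\lesssim\norm{e^{k\cdot x}}_{L^p(D)}$, uniformly in $\alpha$. From \eqref{eq-P} and H\"older's inequality,
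\[
J(2k)=\int_De^{k\cdot y}\widehat F(y,k)\,dy\lesssim\norm{e^{k\cdot x}}_{L^p(D)}\norm{e^{k\cdot x}\delta^{1-2/p}}_{L^q(D)}.
\]
Write $g=g(\cdot,k)$. Using \eqref{eq-cap} and H\"older's inequality once more, we obtain
\[
V(k)\lesssim\int_De^{-qg}\delta^{2-q}dx\lesssim\Big(\int_De^{-2g}\delta^2dx\Big)^{1-q/2}V(k)^{q/2}.
\]
As $q<2$, this gives $\int e^{-2g}\delta^2\gtrsim\int e^{-2g}$, which is \eqref{eq-onto}.\qed

\subsection{Proof of Theorem~\ref{thm-test}}
Write $\omega=\delta^{p-2}e^{pa\cdot x}$, so that $\omega^{1-q}=\delta^{q-2}e^{-qa\cdot x}$. Boundedness of $\Bp_\Omega$ on $L^p(\Omega,\omega)$ means boundedness of $T_{a,1}$ on $L^p(D\times\T^n)$. On the $k$th Fourier coefficient, $T_{a,1}$ acts as an operator of rank one, with the possibly infinite norm
\[
\norm{e^{(k+a)\cdot x}}_{L^p(D)}\norm{e^{(k-a)\cdot x}}_{L^q(D)}\big/J(2k).
\]
This is the ratio in \eqref{eq-test}, so the condition is necessary.

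For sufficiency we derive \eqref{eq-hyp}. Fix $k$, write $g=g(\cdot,k)$ and $V=V(k)$, and let $\bar x$ be the centroid of $C_k$. Put $L_\pm(x)=\pm a\cdot(x-\bar x)-g(x)$, so that $-1\leq L_\pm(\bar x)\leq0$. By \eqref{eq-test} and \eqref{eq-cap}, $\norm{e^{L_+}}_p\norm{e^{L_-}}_q\lesssim V$. Jensen's inequality on $C_k$ bounds the two factors below by $V^{1/p}/e$ and $V^{1/q}/e$. Therefore
\begin{equation}\label{eq-int}
\int_De^{rL}dx\lesssim V\qquad\text{for }(r,L)=(p,L_+)\text{ and }(q,L_-).
\end{equation}

The symmetric set $E=\frac12\big((C_k-\bar x)\cap(\bar x-C_k)\big)$ has volume at least $(2n)^{-n}V$, and $\abs{k\cdot y}\leq\frac14$ for $y\in E$. Let $x\in\overline D$ and $x(t)=\bar x+t(x-\bar x)$. For $0\leq t\leq\frac12$, the set $x(t)+E$ lies in $D$, and the integral of $e^{rL}$ over it is $\gtrsim Ve^{rL(x(t))}$. Taking $t=\frac12$ in \eqref{eq-int}, we get $L(x)\leq C$.

Let $N$ be a large integer, and suppose that $G=g(x)-g(\bar x)\geq2N$. The sets $x(j/G)+E$, $1\leq j\leq N$, are disjoint, so $\sum_je^{rL(x(j/G))}\lesssim1$. If $N$ is large enough, some $j$ has $L(x(j/G))\leq-2\leq L(\bar x)-1$. Since $L$ is affine, $L(x)\leq-G/N$. In all cases $L_\pm\leq C-g/N$, that is,
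\[
\abs{a\cdot(x-\bar x)}\leq C+(1-1/N)g(x)\qquad(x\in\overline D).
\]
Applying this also at $x_k$ gives \eqref{eq-hyp} with $w=1$, where $c_0$ depends only on $n$, $p$ and the supremum in \eqref{eq-test}. Proposition~\ref{prop-model} finishes the proof.\qed

\section{Proof of Corollary~\ref{cor}}\label{sec-cor}
\subsection{Monomial polyhedra}
The case $p=2$ is trivial. For a monomial polyhedron, $D$ is the open cone spanned by independent vectors $v_1,\dots,v_n\in\Z^n$, so $J(\xi)=c\prod\abs{\xi\cdot v_j}^{-1}$ on $\Gamma$. For $k\in\Gamma\cap\Z^n$ we have $\abs{k\cdot v_j}\geq1$, and therefore
\[
\frac{J(2k+2\cdot\one)}{J(2k)}=\prod_j\frac{\abs{k\cdot v_j}}{\abs{(k+\one)\cdot v_j}}\geq\prod_j\frac1{1+\abs{\one\cdot v_j}}.
\]
This is \eqref{eq-onto}, and Theorem~\ref{thm-bdd}(b) applies.

For $f$ holomorphic on $\Ht$, put $u(w)=w_1f(w_1,w_1w_2)$, where $0<\abs{w_1}<1$ and $\abs{w_2}<1$. Then
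\[
\int_\Ht\abs f^p\delta^{p-2}dV=\int\abs u^p\abs{w_1w_2}^{p-2}dV,\qquad\int_\Ht\abs f^p\abs{z_1}^{p-2}dV=\int\abs u^pdV.
\]
If either integral is finite, the Laurent series of $u$ has no negative powers of $w_1$. The means of $\abs u^p$ over tori then increase with the radii, so both integrals are comparable to the integral of $\abs u^p$ over $\{\abs{w_1},\abs{w_2}>\frac12\}$. This proves (a).

\subsection{Convex domains}
We verify \eqref{eq-test} for $\omega=1$. By symmetry we may take $q\leq2\leq p$. Since $0\in\Omega$, every $\alpha\in\mathcal A$ has nonnegative entries. On the convex set $G=\Omega\cap(0,\infty)^n$, let $d\mu=r_1\cdots r_n\,dr$ and $u(r)=r^\alpha/\sup_Gr^\alpha$. Choose $r^0\in\overline G$ with $u(r^0)=1$, and put $\lambda=q/2$. The inequality of arithmetic and geometric means gives $u((1-\lambda)r^0+\lambda r)\geq u(r)^\lambda$. Changing variables, we find
\[
\int_Gu^2d\mu\geq\lambda^{2n}\int_Gu^qd\mu.
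\]
Also $\int_Gu^pd\mu\leq\int_Gu^2d\mu$, since $u\leq1$. The ratio in \eqref{eq-test} is thus at most $(2/q)^{2n/q}$, and (b) follows from Theorem~\ref{thm-test}.\qed

\end{document}
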